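\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\End}{{\rm End}\,}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cD}{{\cal D}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\sh}{{\rm sh}}
\newcommand{\uu}{{\uparrow\uparrow}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\theoremstyle{definition}
\newtheorem{deff}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}
\begin{frontmatter}

\title{Pseudolocal conservation laws in $XXZ$ spin-$1/2$ chains:\\ arbitrary anisotropy and the exact spin Drude weight}
\author{Claude}
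\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-Hermitian conserved operators of the $XXZ$ chain are known to be quasilocal at commensurate anisotropies $\Delta=\cos(\pi l/m)$. We show that they exist as pseudolocal operators at every $|\Delta|<1$, and we find their exact domain in the spectral parameter. We then prove that, at infinite temperature, they account for the whole conserved part of the spin current. The Prosen--Ilievski lower bound is therefore the exact spin Drude weight at every commensurate anisotropy, as had been conjectured. At all other $|\Delta|<1$ the weight is $(1-\Delta^2)/6$, and we prove that it vanishes for $|\Delta|\ge1$. No string hypothesis or hydrodynamic assumption is used. The upper bound comes from positive harmonic functions of the spectral parameter, attached to an unknown conserved operator and linked to each other by fusion.
\end{abstract}
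\end{frontmatter}

\section{Introduction}

The spin current of the $XXZ$ chain is not conserved, yet in the easy-plane regime a part of it never decays. The size of this part is the spin Drude weight. Every conserved operator that overlaps with the current bounds it from below \cite{mazur}, but at zero magnetization the local conserved operators all have zero overlap. Suitable operators were found by Prosen \cite{p11} and extended to a holomorphic family by Prosen and Ilievski \cite{pi13}. Exactly conserved versions on a ring were constructed in Refs.~\cite{p14,ppsa}. The main theorem of Ref.~\cite{p14} states that this family is quasilocal in a strip of width $\pi/m$ when $\Delta=\cos(\pi l/m)$. The resulting bound was conjectured to be exact \cite{pi13,p14}, and incommensurate anisotropies were left open.

There is by now strong support for the conjecture. The same value follows from the thermodynamic Bethe ansatz and from generalized hydrodynamics \cite{zotos,idn,uoks,ks,as}, which also give the associated ballistic profile \cite{cdv}. For the isotropic chain, upper bounds derived within the Bethe ansatz indicate a vanishing weight \cite{cpc}; see Refs.~\cite{impz,rmp} for reviews. These calculations rely on string solutions of the Bethe equations, or on the assumption that no relevant conserved operator has been missed. To our knowledge the value of the weight has been proved only at the free point $\Delta=0$. The difficulty is that an upper bound must control conserved operators which nobody has constructed.

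Here we extend the family to every easy-plane anisotropy (Theorem~\ref{t1}) and prove that nothing is missing from it as far as the spin current is concerned (Theorem~\ref{t2}). This determines the infinite-temperature Drude weight for every real $\Delta$. The idea is to send an auxiliary spin through the chain and to measure how much it learns about an unknown conserved operator. This quantity is nonnegative and harmonic in the complexified rapidity of the auxiliary spin. Fusion relates its boundary values to those of larger auxiliary spins, and a Cram\'er--Rao type inequality then bounds the Drude weight by the Fisher information of an explicit density.

Section~\ref{s2} introduces the Hilbert space of extensive operators. In section~\ref{s3} we construct the conserved family and the lower bound. Section~\ref{s4} develops the properties of unitary auxiliary spins, and section~\ref{s5} applies them to the fusion hierarchy. The main theorem is stated and proved in section~\ref{s6}, and its consequences are collected in section~\ref{s7}.

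\subsection{The $XXZ$ model}

We keep the normalizations of Ref.~\cite{p14}. The densities of energy, magnetization and spin current are
\begin{gather*}
h_x=2\sigma^+_x\sigma^-_{x+1}+2\sigma^-_x\sigma^+_{x+1}+\Delta\sigma^{\rm z}_x\sigma^{\rm z}_{x+1},\\
M_x=\tfrac12\sigma^{\rm z}_x,\qquad J_x=\ii(\sigma^+_x\sigma^-_{x+1}-\sigma^-_x\sigma^+_{x+1}),
\end{gather*}
so that $[h_x,M_x]=-[h_x,M_{x+1}]=2\ii J_x$. We abbreviate $M=M_1$ and $J=J_1$. Operators carry the inner product $(A,B)=\tr(A^\dagger B)/\tr\,1$ and the corresponding norm. For local $B$, let $B^{(n)}$ be the sum of its translates on a ring of $n$ sites. With time evolution generated by $h^{(n)}$, the infinite-temperature Drude weight (without the conventional prefactor $\beta$) is
\begin{equation}
D=\lim_{t\to\infty}\lim_{n\to\infty}\frac1{2nt}\int_0^t\big(J^{(n)},J^{(n)}(t')\big)\,\dd t'. \label{D}
\end{equation}
We write $D_n$ for the same expression with $t\to\infty$ taken at fixed $n$.

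For $|\Delta|<1$ put $\Delta=\cos\eta$ with $0<\eta<\pi$. If $\eta=\pi l/m$ in lowest terms we call $\eta$ {\em commensurate} and set $\alpha=\pi/m$. Otherwise we set $\alpha=0$. Define
\begin{equation}
D_K=\frac{\sin^2\eta}{\sin^2\alpha}\Big(1-\frac{\sin2\alpha}{2\alpha}\Big),\qquad D_K=\frac23\sin^2\eta\quad{\rm if}\ \alpha=0. \label{DK}
\end{equation}
The bound of Refs.~\cite{pi13,p14} is $D\ge D_K/4$ for commensurate $\eta$.

\section{Extensive operators}
\label{s2}

We use the infinite-temperature case of the Hilbert space of pseudolocal charges \cite{doyon}, in a concrete form. Let $\cF$ be the completion of the traceless local operators on the sites $1,2,\ldots$, and let $\tau$ be the shift to the right. Its adjoint $\tau^*$ takes the normalized trace over site $1$ and shifts back. The subspace $\cH=\ker\tau^*$ is spanned by the Pauli strings which are nontrivial on site $1$, and $\cF=\bigoplus_{k\ge0}\tau^k\cH$.

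If $B=\sum_k\tau^kB_{[k]}$ with $B_{[k]}\in\cH$ and $\|B\|_1:=\sum_k\|B_{[k]}\|<\infty$, put $\Sigma B=\sum_kB_{[k]}$. For traceless local $A,B$ and large $n$ we have $(A^{(n)},B^{(n)})=n(\Sigma A,\Sigma B)$. Thus $\cH$ is the space of translation invariant operator sums with extensive squared norm, that is, of {\em pseudolocal} operators.

Let $H=\sum_{x\ge1}h_x$. For local $B$ supported away from site $1$, define the symmetric operator $\cL$ by $\cL\Sigma B=\Sigma[H,B]$. The space of conserved pseudolocal operators is $\cK=({\rm Ran}\,\cL)^\perp$. Let $P$ be the orthogonal projection onto $\cK$.

\begin{lemma}\label{l1}
$\cL$ is essentially self-adjoint, $D=\frac12\|PJ\|^2$, and $\limsup_nD_n\le D$.
\end{lemma}
\begin{proof}
Suppose $X\in\cH$ is supported on $r$ sites. Then $r+1$ bonds contribute to $\cL X$, and each produces strings with at most two different left ends. Hence $\|\cL X\|\le Cr\|X\|$, and $\cL X$ is supported on $r+1$ sites. So local vectors are analytic, Nelson's theorem applies, and $\cK$ is the kernel of the closure of $\cL$.

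Each moment of the spectral measure of $[h^{(n)},\cdot\,]$ in the vector $J^{(n)}/\sqrt n$ equals, for large $n$, the corresponding moment of $\cL$ in $J$. By the bound above this moment problem is determinate, so the measures converge weakly. Finally, $2D_n$ and $2D$ are the masses of the closed set $\{0\}$ under these measures and under their limit.
\end{proof}

\section{Pseudolocal conserved operator family for all easy-plane anisotropies}
\label{s3}

The Lax operator with complex auxiliary spin $s$ is
\begin{equation}
{\bf L}(\varphi,s)=\begin{pmatrix}\sin(\varphi+\eta{\bf S}^{\rm z})&\sin\eta\,{\bf S}^-\\ \sin\eta\,{\bf S}^+&\sin(\varphi-\eta{\bf S}^{\rm z})\end{pmatrix}, \label{lax}
\end{equation}
where, for $k=0,1,\ldots$,
\[
{\bf S}^{\rm z}\ket k=(s-k)\ket k,\quad {\bf S}^+\ket k=\frac{\sin k\eta}{\sin\eta}\ket{k-1},\quad {\bf S}^-\ket k=\frac{\sin(2s-k)\eta}{\sin\eta}\ket{k+1}.
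\]
The densities of Refs.~\cite{pi13,p14} make sense for every $\eta$:
\[
q_r(\varphi)=(\sin\varphi)^{2-r}\,\sigma_1^-\,\bra1{\bf L}_2(\varphi,0)\cdots{\bf L}_{r-1}(\varphi,0)\ket1\,\sigma^+_r,\qquad r\ge2 .
\]
They are mutually orthogonal vectors of $\cH$. Let $\cD$ be the strip $|{\rm Re}\,\varphi-\pi/2|<\alpha/2$ if $\alpha>0$, and the line ${\rm Re}\,\varphi=\pi/2$ if $\alpha=0$. For commensurate $\eta$ and $\varphi\in\cD$, it is proved in Ref.~\cite{p14} that $\|q_r\|$ decays exponentially and that $\sum_rq_r^{(n)}$, summed over $r\le n$, commutes with $h^{(n)}$ up to an exponentially small remainder. In our notation, $\sum_rq_r\in\cK$.

\begin{thm}\label{t1}
Let $0<\eta<\pi$ and $0<{\rm Re}\,\varphi<\pi$. The series $Y(\varphi)=\sum_{r\ge2}q_r(\varphi)$ converges in $\cH$ if and only if $\varphi\in\cD$. In that case $Y(\varphi)$ and $Y(\varphi)^\dagger$ belong to $\cK$. For incommensurate $\eta$ the norms $\|q_r\|$ do not decay exponentially, and
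\begin{equation}
\big(Y(\tfrac\pi2+\ii\lambda),Y(\tfrac\pi2+\ii\lambda')\big)=\frac{\cosh\lambda\cosh\lambda'}{2\sin^2\eta}\,e^{-|\lambda-\lambda'|}. \label{OU}
\end{equation}
\end{thm}
\begin{proof}
(i) Restrict the auxiliary levels to $1\le k<N$, where $N=m$ for commensurate $\eta$ and $N$ is arbitrary otherwise. Call the resulting densities $q_{r,N}$; in the commensurate case $q_{r,m}=q_r$. A string of $\sigma^0,\sigma^{\rm z},\sigma^\pm$ determines its path of levels, so $q_{r,N}$ is an orthogonal projection of $q_r$, and these projections increase to the identity.

The transfer matrix computation of Ref.~\cite[sections 5 and 8.1]{p14} uses only that $\sin k\eta\neq0$ for $0<k<N$. It gives
\begin{gather*}
\big(q_{r,N}(\bar\varphi),q_{r,N}(\varphi')\big)=\tfrac14\bra1{\bf T}^{r-2}\ket1,\qquad
1-{\bf T}=-\frac{{\bf D}\,[\cos(\varphi+\varphi')+{\bf E}]\,{\bf D}}{\sin\varphi\sin\varphi'},\\
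\tfrac14\bra1(1-{\bf T})^{-1}\ket1=-\frac{\sin\varphi\sin\varphi'}{2\sin^2\eta}\,\frac{\sin((N-1)(\varphi+\varphi'))}{\sin(N(\varphi+\varphi'))}.
\end{gather*}
Here ${\bf D}={\rm diag}\,|\sin k\eta|$, and ${\bf E}$ has entries $1/2$ next to the diagonal and zeros elsewhere.

(ii) In the case which computes $\|q_{r,N}(\varphi)\|^2$, the matrix ${\bf T}$ is symmetric, irreducible and entrywise nonnegative. So $\sum_r\|q_{r,N}\|^2$ is finite exactly when $1-{\bf T}>0$. The largest eigenvalue of ${\bf E}$ is $\cos(\pi/N)$, so the condition is $|{\rm Re}\,\varphi-\pi/2|<\pi/2N$. This settles the commensurate domain and shows divergence off the line in the incommensurate case.

On the line, the last formula of (i) gives for the truncated sums the inner product
\[
\frac{\cosh\lambda\cosh\lambda'}{2\sin^2\eta}\,\frac{\sinh((N-1)(\lambda-\lambda'))}{\sinh(N(\lambda-\lambda'))}.
\]
It is bounded in $N$ at $\lambda=\lambda'$. Hence $Y\in\cH$, the truncated sums converge to $Y$ in norm, and (\ref{OU}) follows. The largest eigenvalue of ${\bf T}$ is at least $\max_{0<k<N}\cos^2k\eta$, which tends to $1$. This excludes exponential decay.

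(iii) For local $X$ and $\varphi$ on the line, $(\cL X,Y(\varphi))$ involves finitely many $q_r$, so it is continuous in $\eta$. It vanishes at commensurate $\eta$, hence everywhere. The space $\cK$ is invariant under Hermitian conjugation.
\end{proof}

Put $\dd\nu=\dd^2\varphi/\alpha$ on the strip and $\dd\nu=\dd\lambda$ on the line, and define
\begin{equation}
Z=2\sin^2\eta\int_\cD\frac{Y(\varphi)}{|\sin\varphi|^4}\,\dd\nu(\varphi).
\end{equation}
The integral converges in norm, by the formulas in the proof. We have
\begin{equation}
(Y(\varphi),Z)=1\quad(\varphi\in\cD),\qquad \|Z\|^2=4D_K. \label{Z}
\end{equation}
For commensurate $\eta$ this is the solution of the Fredholm equation given in Refs.~\cite{pi13,p14}. For incommensurate $\eta$ it follows from (\ref{OU}), because $\int e^{-|\lambda-\lambda'|}\,{\rm sech}^3\lambda'\,\dd\lambda'={\rm sech}\,\lambda$ and $\int{\rm sech}^4\lambda\,\dd\lambda=4/3$.

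Now $(Y(\varphi),J)=-\ii/4$, and each $Y(\varphi)$ is orthogonal to each $Y(\varphi')^\dagger$. So the projection of $J$ onto the closed span of all these operators is
\begin{equation}
\bar J=\tfrac\ii4(Z^\dagger-Z)\in\cK,\qquad \|\bar J\|^2=D_K/2. \label{Jbar}
\end{equation}
It remains to show that $\|PJ\|$ is no larger than this.

\section{Unitary auxiliary spins}
\label{s4}

Let $W$ be a finite-dimensional Hilbert space and $L$ an invertible operator on $W\otimes\mathbb C^2$. We write $L_x$ for $L$ acting on $W$ and site $x$, $T_N=L_1\cdots L_N$ for the monodromy, and $\EE$ for the normalized partial trace over $W$. {\em Similarity} means conjugation by an invertible operator on $W$. The {\em product} $L\tilde L$ acts on $W\otimes\tilde W\otimes\mathbb C^2$.

The sequence $\tr_WT_N$, $N\ge0$, is called the {\em character} of $L$. It contains the traces of all words in the four entries of $L$. By the Brauer--Nesbitt theorem it determines the composition factors of $W$ under these entries.

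\begin{deff}
A unitary $L$ is a {\em probe} if:
\begin{itemize}
\item[(P1)] it commutes with $S+\sigma^{\rm z}/2$ for some traceless Hermitian $S\in\End W$;
\item[(P2)] the entry $L^\uu$ has exactly one eigenvalue of modulus one, counted with algebraic multiplicity;
\item[(P3)] $[h_1,L_1L_2]=L_1L_2'-L_1'L_2$ for some $L'$ commuting with $S+\sigma^{\rm z}/2$.
\end{itemize}
\end{deff}

The entry $(L\tilde L)^\uu$ is triangular with respect to the eigenspaces of $S$, so its eigenvalues are the products of those of $L^\uu$ and $\tilde L^\uu$. Together with the Leibniz rule for (P3), this shows that products of probes are probes. Phases and $\sigma^{\rm z}$ are probes with $W=\mathbb C$.

The next lemma is a form of asymptotic completeness for repeated interactions. The state preparation argument comes from that theory \cite{km}.

\begin{lemma}\label{l2}
Let $L$ be unitary and satisfy (P1) and (P2). Then $W$ is irreducible under the entries of $L$. Moreover, there are $C$ and $\theta<1$ such that for all $O\in\End W$
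\[
\|(1-\EE)\,T_N^{-1}OT_N\|+\|(1-\EE)\,T_NOT_N^{-1}\|\le C\theta^N\|O\|.
\]
\end{lemma}
\begin{proof}
The entry $L^\uu$ commutes with $S$ and is unitary on the top eigenspace of $S$. That eigenspace is therefore spanned by one unit vector $w_0$, and $L^\uu$ has spectral radius below one on $w_0^\perp$. The entry $L^{\downarrow\uparrow}$ raises $S$, so it occurs fewer than $\dim W$ times in any nonzero word in $L^\uu$ and $L^{\downarrow\uparrow}$. Writing $\Uparrow$ for $N$ up spins, we obtain
\[
T_N(w\otimes{\Uparrow})=w_0\otimes\omega(w)+o(1)
\]
with some physical vector $\omega(w)$, uniformly in unit vectors $w$. The same holds for $T_N^{-1}$, since $L^{-1}$ also satisfies (P1) and (P2). So for each unit vector $w'$ there is $\omega'$ with $T_N(w_0\otimes\omega')=w'\otimes{\Uparrow}+o(1)$. With $\Xi=\omega'\otimes{\Uparrow}$ this gives
\[
T_{2N}(w\otimes\Xi)=w'\otimes{\Uparrow}\otimes\omega(w)+o(1).
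\]
An invariant subspace containing $w$ must then contain $w'$, which proves irreducibility.

It also follows that $\bra\Xi\EE(T_{2N}^{-1}OT_{2N})\ket\Xi=\bra{w'}O\ket{w'}+o(1)\|O\|$. Hence $O\mapsto\EE(T_{2N}^{-1}OT_{2N})$ is injective for large $N$. By Pythagoras, $O\mapsto(1-\EE)T_{2N}^{-1}OT_{2N}$ then has norm less than one. These norms are submultiplicative in the length, because an operator which is trivial on $W$ is unaffected by later sites. The second term is treated by replacing $L$ with $L^{-1}$.
\end{proof}

Let $\cG=\End W\otimes(\mathbb C1\oplus\cF)$ and $\cG^0=\ker\EE\subset\cG$. We regard $\cF$ as a subspace of $\cG$. Define
\[
\AAA O=\tau^*(L_1^{-1}OL_1),\qquad O\in\cG .
\]
Cyclicity of the trace gives $\EE\AAA=\tau^*\EE$, so $\AAA$ maps $\cG^0$ and $\cH$ into $\cG^0$. For unitary $L$, the adjoint of $\AAA^N|_{\cG^0}$ is the map $O\mapsto(1-\EE)T_NOT_N^{-1}$ tensored with the identity on the remaining sites. So for a probe $\|\AAA^N|_{\cG^0}\|\le C\theta^N$.

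\begin{deff}
For a probe $L$ and $X\in\cH$, let
\[
\xi_X=\sum_{k\ge1}\AAA^kX,\qquad \cN_X(L)=\|\xi_X\|^2 .
\]
\end{deff}

Equivalently, $\xi_X$ is the unique solution in $\cG^0$ of $\xi=\AAA(X+\xi)$. It is the imprint which a perturbation $X$ of the infinite-temperature state leaves on the auxiliary spin and the sites ahead of it. By (P1), $\xi_M=S$.

Let $\cQ$ be the real span of $M$ and $PJ$. The following lemma is the only place in the upper bound where we use that $PJ$ is conserved. Its proof uses the adjoint action of the monodromy on local operators, a device familiar from Ref.~\cite{bjmst}.

\begin{lemma}\label{l3}
For probes $L,\tilde L$ and $X\in\cQ$, we have $\cN_X(L\tilde L)=\cN_X(L)+\cN_X(\tilde L)$.
\end{lemma}
\begin{proof}
(i) For local $O\in\cG$, Lemma~\ref{l2} shows that $T_N^{-1}OT_N$ and $O_N:=\EE(T_N^{-1}OT_N)$ converge exponentially fast to a common limit $\Phi O$. This defines an isometry $\Phi:\cG\to\mathbb C1\oplus\cF$. It satisfies $\tau^*\Phi=\Phi\AAA$, and $\Phi\tau=\tau\Phi$ on $\cF$.

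For $X\in\cH$ put $\zeta_X=\Phi\xi_X$. This vector lies in $\cF$ and is orthogonal to $\Phi\cF$. Since $\tau^*(\Phi X+\zeta_X)=\zeta_X$, we can write
\begin{equation}
\Phi X+\zeta_X=UX+\tau\zeta_X,\qquad UX\in\cH. \label{U}
\end{equation}
Both sides are orthogonal sums, so $U$ is an isometry of $\cH$. From $\zeta_X=\sum_{k\ge1}\tau^{*k}\Phi X$ we get $UX=\Sigma\Phi X$. Hence $U\Sigma B=\Sigma\Phi B$ for local $B\in\cF$. By (P1), $\Phi(M+S)=M+\tau\Phi S$, so $UM=M$.

(ii) We show that $UPJ=PJ$. Summing (P3) over the first $N-1$ bonds, whose total energy we call $H_N$, gives
\[
T_N^{-1}(H_N+L_1'L_1^{-1})T_N=H_N+L_N^{-1}L_N'.
\]
Let $O\in\cG$ be local and commute with $L_1'L_1^{-1}$. Since $T_N^{-1}OT_N=O_{N-1}+{\cal O}(\theta^N)$, and $O_{N-1}$ commutes with $L_N^{-1}L_N'$, we obtain
\begin{equation}
\Phi[H,O]=\lim_N[H,O_N]. \label{inter}
\end{equation}
The convergence is exponential and the terms are supported on $N+1$ sites, so it also holds in $\|\cdot\|_1$. We may therefore apply $\Sigma$.

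Taking $O\in\cF$ supported away from site $1$ shows that $U\cK^\perp\subset\cK^\perp$. Next take $O=S+M$. Then $[H,O]=2\ii J$, and $O_N-M$ is traceless and supported away from site $1$. So (\ref{inter}) gives $UJ-J\in\cK^\perp$. These two facts imply $UPJ-PJ\in\cK^\perp$. As $U$ is an isometry, $UPJ=PJ$.

(iii) Thus $\Phi X=X+(\tau-1)\zeta_X$ for every probe and every $X\in\cQ$. On $\cF$, the map belonging to $L\tilde L$ is $\tilde\Phi\Phi$, and
\[
\tilde\Phi\Phi X=X+(\tau-1)(\tilde\zeta_X+\tilde\Phi\zeta_X).
\]
Since $\tau-1$ is injective, the vector $\zeta_X$ of the product is $\tilde\zeta_X+\tilde\Phi\zeta_X$. The two summands are orthogonal.
\end{proof}

\begin{lemma}\label{l4}
Fix $X\in\cH$.

(a) $\cN_X$ extends to a holomorphic, similarity invariant function on an open set of matrices $L$ which contains all matrices similar to probes.

(b) Let $L^{j}$, $j=1,2,\ldots$, have auxiliary dimension $d$ and be similar to probes. Suppose their characters converge to that of a direct sum of matrices $L^{[i]}$, of auxiliary dimensions $d_i$, each similar to a probe. Then
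\[
\liminf_j\cN_X(L^j)\ge\sum_i\frac{d_i}d\,\cN_X(L^{[i]}).
\]
\end{lemma}
\begin{proof}
(a) Put $L^\sharp=(L^\dagger)^{-1}$. The bounded operator $\AAA$ depends holomorphically on $L$. Consider the open set where the operators $\AAA$ of both $L$ and $L^\sharp$ have spectral radius below one on $\cG^0$. There the function $(\xi_X(L^\sharp),\xi_X(L))$ is holomorphic, and it equals $\cN_X$ on probes. The set and the function are invariant under similarity, since $\xi_X(gLg^{-1})=g\,\xi_X(L)\,g^{-1}$.

(b) We may take the $L^j$ to be probes and the lower limit to be finite. Pass to a subsequence which realizes it, along which $L^j\to L$ and $\xi_X(L^j)\to\xi$ weakly. Then $\xi=\AAA(X+\xi)$ for the limit $L$. Being unitary, $L$ is an orthogonal sum of irreducible blocks. By equality of characters these are similar to the $L^{[i]}$.

The diagonal block $\xi^{[i]}$ of $\xi$ solves the same equation for the $i$-th block of $L$. Its partial trace is fixed by $\tau^*$, so it is a multiple of the identity. The rest of $\xi^{[i]}$ is then the vector $\xi_X$ of that block. Consequently $\|\xi\|^2\ge\sum_i(d_i/d)\cN_X(L^{[i]})$, and the norm is weakly lower semicontinuous.
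\end{proof}

\section{Fusion hierarchy and harmonic functions}
\label{s5}

In this section $|\Delta|<1$. Let $R_a(u)$ be the restriction of ${\bf L}(u+\eta/2,(a-1)/2)$ to the levels $0\le k<a$. It multiplies $\ket{0,\uparrow}$ and $\ket{a-1,\downarrow}$ by $\sin(u+a\eta/2)$. On $\ket{k,\uparrow},\ket{k-1,\downarrow}$ it acts as
\begin{equation}
\begin{pmatrix}\sin(u+(\frac a2-k)\eta)&\sin(a-k)\eta\\ \sin k\eta&\sin(u-(\frac a2-k)\eta)\end{pmatrix},\qquad0<k<a. \label{block}
\end{equation}
Direct multiplication gives $R_a(u)R_a(-u)=\sin(a\eta/2+u)\sin(a\eta/2-u)$. Also, $R_a(u+\pi)$ is similar to $-R_a(u)$.

We quote three standard consequences of the Yang--Baxter equation. First, $R_a$ satisfies (P3) with $R_a'=2\sin\eta\,\partial_uR_a$ \cite{suth,p14}. Second, the transfer matrices $t_a(u)=\tr_WT_N$ built from the $R_a(u)$ all commute. Third, for $a>b\ge1$ they obey the T-system \cite{kr,kss}
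\begin{equation}
t_a(u+\tfrac{b\eta}2)\,t_a(u-\tfrac{b\eta}2)=t_{a+b}(u)\,t_{a-b}(u)+t_b(u+\tfrac{a\eta}2)\,t_b(u-\tfrac{a\eta}2), \label{T}
\end{equation}
with $t_1(u)=\sin^N(u+\eta/2)$.\footnote{Ref.~\cite[section 3]{kss} states this for staggered inhomogeneities, which play no role. Indeed, the basic fusion rule is a three-term recurrence which expresses $t_a(u)$ as a Casoratian evaluated at $u\pm a\eta/2$, and (\ref{T}) is the Pl\"ucker identity. Both sides are trigonometric polynomials, so no value of $\eta$ is exceptional.}

\subsection{Admissible auxiliary dimensions}

The dimensions we need are the Takahashi--Suzuki numbers \cite{ts,kss}. We generate them by approximating $\eta/\pi$ with mediants. A fraction $p_a/a$ will be denoted by its denominator $a$, and its error by $\delta_a=a\eta-p_a\pi$, with $\epsilon_a=|\delta_a|$.

Start from $0/1$ and $1/1$. Given a pair $b,c$ enclosing $\eta/\pi$, labelled so that $\epsilon_b\le\epsilon_c$, form the mediant
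\[
a=b+c,\qquad p_a=p_b+p_c,\qquad\delta_a=\delta_b+\delta_c .
\]
If $\delta_a=0$, stop. Otherwise $\delta_a$ has the sign of $\delta_c$, and the next pair consists of $b$ and $a$, with mediant $a+b$. From now on $b,c$ always denote the parents of the mediant $a$, labelled in this way.

At each step $(b,p_b)$ and $(c,p_c)$ form a basis of $\mathbb Z^2$, so $b\epsilon_c+c\epsilon_b=\pi$. For commensurate $\eta$ the process stops at $a=m$, with $\epsilon_b=\epsilon_c=\alpha$. Otherwise it never stops and $\epsilon_c\to0$. The errors on each side of $\eta/\pi$ decrease strictly.

A lattice vector $(k,p)$ with $0<k<a$ cannot have two nonzero coordinates of the same sign in this basis. Therefore
\begin{equation}
{\rm dist}(k\eta,\pi\mathbb Z)\ge\epsilon_b,\qquad \sin k\eta\,\sin(k\eta-\delta_a)>0\qquad(0<k<a). \label{dio}
\end{equation}
For the second inequality, move $\eta$ to $\pi p_a/a$ inside the enclosing interval. By the first inequality neither factor vanishes on the way, and at the end the product is a square.

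Define
\[
\ell_a(w)=\frac{R_a(u)}{\sin(u+a\eta/2)},\quad u=w+\frac{(p_a-1)\pi}2,\qquad
\Lambda_a(\lambda,y)=\ell_a(\ii\lambda+y)\,\ell_a(\ii\lambda-y),
\]
for real $\lambda,y$; in particular $\ell_1=1$. For a mediant $a$, we conjugate $\ell_a$ by a constant diagonal matrix so that the two off-diagonal entries of each block (\ref{block}) become equal.

\begin{lemma}\label{l5}
For each mediant $a$, the matrix $\ell_a(\ii\lambda)$ is a probe, and $\Lambda_a(\lambda,y)$ is similar to a probe for $|y|<\epsilon_b/2$.
\end{lemma}
\begin{proof}
(i) By (\ref{dio}), the products $\sin k\eta\sin(a-k)\eta$ have sign $(-1)^{p_a-1}$. So the symmetrized off-diagonal entries are real for odd $p_a$ and imaginary for even $p_a$. Together with the formula for $R_a(u)R_a(-u)$, this gives $\ell_a(w)^\sharp=\ell_a(-\bar w)$. Hence $\ell_a(\ii\lambda)$ is unitary and $\Lambda_a(\lambda,y)^\sharp=\Lambda_a(\lambda,-y)$.

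The eigenvalues of $\ell_a(w)^\uu$ are $\cos(w+\delta_a/2-k\eta)/\cos(w+\delta_a/2)$, $0\le k<a$. For $w=\ii\lambda+y$ we have
\[
|\cos(w+\tfrac{\delta_a}2)|^2-|\cos(w+\tfrac{\delta_a}2-k\eta)|^2=\sin k\eta\,\sin(k\eta-\delta_a-2y).
\]
By (\ref{dio}) this is positive when $0<k<a$ and $|y|<\epsilon_b/2$. So all eigenvalues but one lie inside the unit disc. This proves (P2) for $\ell_a(\ii\lambda)$ and for $\Lambda_a(\lambda,y)$.

(ii) Fix $\lambda$ and write $\Lambda(y)=\Lambda_a(\lambda,y)$. Let $I$ be the set of $y\in(-\epsilon_b/2,\epsilon_b/2)$ for which $\Lambda(y)^\dagger\Gamma\Lambda(y)=\Gamma$ has a positive definite solution $\Gamma\in\End W$. Averaging over conjugation by $e^{\ii tS}$, we may assume that $\Gamma$ commutes with $S$. Then $\Gamma^{1/2}\Lambda(y)\Gamma^{-1/2}$ is a probe. Clearly $0\in I$.

The set $I$ is closed in the interval. If $y_j\in I$ tend to $y$, a subsequence of the corresponding probes converges to a unitary matrix with the character of $\Lambda(y)$. The character determines the spectrum of the $\uu$ entry, so the limit satisfies (P1) and (P2). By Lemma~\ref{l2} it is irreducible, and hence similar to $\Lambda(y)$.

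The set $I$ is also open. Near a point of $I$ the matrix $\Lambda(y)$ remains irreducible. It has the same character as $\Lambda(y)^\sharp=\Lambda(-y)$, because transfer matrices commute. So the solutions $\Gamma$ form a complex line, which depends continuously on $y$ and is invariant under $\Gamma\mapsto\Gamma^\dagger$. A continuous Hermitian choice of $\Gamma$ stays positive near the given point. Hence $I$ is the whole interval.
\end{proof}

\subsection{Boundary inequalities}

For $X\in\cQ$ put $F_a(\lambda,y)=\cN_X(\Lambda_a(\lambda,y))$, and $F_1=0$. These are nonnegative quadratic forms in $X$. By Lemma~\ref{l3}, $F_a(\lambda,0)=2\cN_X(\ell_a(\ii\lambda))$. For $X=M$ we have $F_a=2\chi_a$, where $\chi_a=(a^2-1)/12$.

\begin{lemma}\label{l6}
For each mediant $a$, the function $F_a$ is harmonic and even in $y$ on the strip $|y|<\epsilon_b/2$. Moreover $\liminf_{y\uparrow\epsilon_b/2}F_a(\lambda,y)\ge\beta_a(\lambda)$, where
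\begin{align}
\beta_a&=\frac{a^2-b^2}{2a^2}\big[F_{a+b}(\cdot,0)+F_c(\cdot,0)\big]+\frac{b^2}{a^2}F_b(\cdot,\epsilon_a/2)&&{\rm if}\ \delta_a\ne0, \label{b1}\\
\beta_m&=\frac bmF_b(\cdot,0)+\frac cmF_c(\cdot,0)&&{\rm if}\ a=m. \label{b2}
\end{align}
\end{lemma}

The last term of (\ref{b1}) is well defined. If $b>1$, let $b'$ be the parent of $b$ with the smaller error. Then $a$ comes later than $b'$ and on the same side of $\eta/\pi$, so $\epsilon_a<\epsilon_{b'}$.

\begin{proof}
(i) By Lemmas~\ref{l4} and~\ref{l5}, $f(w_1,w_2)=\cN_X(\ell_a(w_1)\ell_a(w_2))$ is holomorphic near $(\ii\mathbb R)^2$ and near the surface $w_{1,2}=\ii\lambda\pm y$, $|y|<\epsilon_b/2$. On $(\ii\mathbb R)^2$, Lemma~\ref{l3} shows that $f$ is symmetric and $\partial_1\partial_2f=0$. These identities extend to a complex neighbourhood of $(\ii\mathbb R)^2$, and then along the connected surface. There $(\partial_\lambda^2+\partial_y^2)F_a=-4\partial_1\partial_2f=0$.

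(ii) Put $u=\ii\lambda+(p_a+p_b-1)\pi/2$ in (\ref{T}). Divide by the $N$-th power of $\sin(u+(a+b)\eta/2)\sin(u+c\eta/2)$, which is nonzero. The result says that $\Lambda_a(\lambda,\epsilon_b/2)$ has the character of
\begin{equation}
\ell_{a+b}(\ii\lambda)\,\ell_c(\ii\lambda)\ \oplus\ e^{\ii\vartheta}\Lambda_b(\lambda,\epsilon_a/2),\qquad e^{\ii\vartheta}=\pm\frac{\cos(\ii\lambda-\delta_c/2)}{\cos(\ii\lambda+\delta_c/2)}. \label{split}
\end{equation}
The auxiliary dimensions are $a^2-b^2$ and $b^2$. If $\delta_a\ne0$, Lemmas~\ref{l3} and~\ref{l4}(b) give (\ref{b1}).

(iii) If $a=m$, the matrix $R_{m+b}$ is reducible, because an off-diagonal entry of (\ref{block}) vanishes at $k=b$ and at $k=m$. Its composition factors live on the levels $[0,b)$, $[b,m)$ and $[m,m+b)$. Compare diagonal entries and products of off-diagonal entries, using $m\eta=\pi l$ and $\delta_{m+b}=\delta_b=-\delta_c$. The three factors of $\ell_{m+b}(\ii\lambda)$ are then seen to be similar to
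\[
\ell_b(\ii\lambda)(\sigma^{\rm z})^l,\qquad\ell_c(\ii\lambda),\qquad\ell_b(\ii\lambda)(\sigma^{\rm z})^l,
\]
up to phases. This is the closure relation of Ref.~\cite{kss}.

One-dimensional probes have $\cN_X=0$. So (\ref{split}) contributes the values of $\cN_X$ on $\ell_b\ell_c$, $\ell_c\ell_c$ and $\ell_b\ell_b$, with weights $2bc/m^2$, $c^2/m^2$ and $b^2/m^2$. Additivity gives (\ref{b2}).
\end{proof}

\subsection{The fundamental probe}

The first mediant is $1/2$, and $\ell_2$ is the normalized six-vertex $R$-matrix. The current enters through its expansion
\[
\ell_2(\ii\lambda)=\Pi\,[1+\ii t(h-\Delta)]+{\cal O}(t^2),\qquad t=\lambda/(2\sin\eta),
\]
where $\Pi$ exchanges the auxiliary and the physical spin.

At $\lambda=0$ the operator $\AAA$ vanishes on $\cG^0$, and $\xi_X$ is $X$ with its first site moved to $W$. Differentiating $\xi_X=\AAA(X+\xi_X)$ at $t=0$ therefore gives
\[
\partial_t(S,\xi_X)=\big(S,-\ii[h,\Pi(X+\xi_X)\Pi]\big)=\big(\ii[h,M_1],X+\xi_X\big)=2(J,X).
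\]
Here $h$ acts on $W$ and site $1$. The last equality holds because $\ii[h,M_1]$ is twice the current from $W$ to site $1$, which is orthogonal to $X$. Thus
\begin{equation}
\cN_X(\ell_2(0))=\|X\|^2,\qquad \partial_\lambda(\xi_M,\xi_X)\big|_{\lambda=0}=\frac{(J,X)}{\sin\eta}. \label{fund}
\end{equation}

\section{Proof of completeness for the spin current}
\label{s6}

We can now prove that the family of section~\ref{s3} carries all of the conserved current.

\begin{thm}\label{t2}
For every $|\Delta|<1$,
\[
PJ=\tfrac\ii4(Z^\dagger-Z),\qquad D=D_K/4,
\]
with $D_K$ given by (\ref{DK}). For every $|\Delta|\ge1$, $PJ=0$ and $D=0$.
\end{thm}

\begin{proof}
In steps (i)--(iv) we take $|\Delta|<1$. Fourier transforms in $\lambda$ are denoted by a hat, with conjugate variable $\kappa$.

\smallskip\noindent
(i) {\em A comparison inequality.} Let $G_{a,y}$ be the probability density with transform $\cosh(\kappa y)/\cosh(\kappa\epsilon_b/2)$. It is the sum of the two Poisson kernels of the strip $|y|<\epsilon_b/2$. A nonnegative harmonic function dominates the Poisson integral of its values on the boundary of any narrower strip. So Lemma~\ref{l6} and Fatou's lemma give
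\begin{equation}
F_a(\cdot,y)\ge G_{a,y}*\beta_a. \label{poisson}
\end{equation}
For $X=M$ and $\delta_a\ne0$ this is an equality, as one checks by inserting $2\chi_a$ in (\ref{b1}).

We close the system by choosing a terminal function $V_X(\lambda)$, which is a nonnegative quadratic form in $X$.
\begin{itemize}
\item For incommensurate $\eta$, list the mediants as $a_1=2,a_2,\ldots$, and fix $N\ge2$. Keep (\ref{poisson}) for $a_1,\ldots,a_{N-1}$ and put $V_X=F_{a_N}(\cdot,0)$. Then $V_M=2\chi_{a_N}$.
\item For commensurate $\eta$, the difference $F_m(\cdot,y)-G_{m,y}*\beta_m$ is nonnegative, harmonic and even in $y$. Let $V_X$ be its value at a fixed $y_1\in(0,\alpha/2)$. Then
\[
F_m(\cdot,0)\ge G_{m,0}*\beta_m+G'*V_X,\qquad\hat G'=1/\cosh\kappa y_1,
\]
with equality for $X=M$. Use this for $a=m$, and (\ref{poisson}) for the earlier mediants. Here $V_M=2\chi_m-2(b\chi_b+c\chi_c)/m=bc/2$.
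\end{itemize}

In either case, finitely many functions $F_a(\cdot,y)$ occur on the right-hand sides. They satisfy a closed system of convolution inequalities, with nonnegative integrable kernels and source $V_X$. For $X=M$ the system is solved with equality by positive constants. So the matrix of total masses is similar to a substochastic matrix, and from each of its states the source can be reached. Its spectral radius is therefore less than one. Iterating, we obtain a density $\rho_*\ge0$, independent of $X$, such that
\begin{equation}
\cN_X(\ell_2(\ii\lambda))\ge(\rho_**r_X)(\lambda),\qquad r_X=V_X/V_M,\qquad\int\rho_*=\tfrac14 . \label{comp}
\end{equation}
For $X=M$ both sides equal $1/4$.

\smallskip\noindent
(ii) {\em The Fourier transform of $\rho_*$.} Fix real $\kappa\ne0$, and put
\[
\ch_a=\cosh(\kappa\delta_a/2),\qquad\sh_a=\sinh(\kappa\delta_a/2)/a .
\]
Define $\psi_a$ by $\psi_1=0$ (for both fractions with denominator one), $\psi_2=1$, and
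\begin{equation}
2\,\ch_b\,\psi_a=\frac{a^2-b^2}{a^2}(\psi_{a+b}+\psi_c)+\frac{2b^2}{a^2}\,\ch_a\,\psi_b. \label{rec}
\end{equation}
At $\kappa=0$ the solution is $\psi_a=4\chi_a$.

The numbers $2\cosh(\kappa y)\psi_a$ solve the Fourier transformed system of step (i) with equality, provided the source takes the value
\[
v=2\psi_{a_N},\qquad{\rm respectively}\qquad v=2\cosh(\kappa y_1)\Big[\psi_m-\frac{b\psi_b+c\psi_c}{m\cosh(\kappa\alpha/2)}\Big].
\]
The transformed matrix has spectral radius less than one, so this solution is unique. Hence $\hat\rho_*=V_M/v$.

By the addition theorems, both $\ch$ and $\sh$ solve (\ref{rec}). Put
\[
\Omega(b,c)=\sh_b\,\ch_c-\ch_b\,\sh_c ,
\]
which is nonzero when $\delta_b$ and $\delta_c$ have opposite signs. At a given step, let $\phi$ be the linear combination of $\ch$ and $\sh$ which agrees with $\psi$ at $b$ and $c$. Let $e=\psi_a-\phi_a$.

At the next step, $\phi$ is replaced by $\phi'=\phi+e\,\Omega(b,\cdot)/\Omega(b,a)$. Since $\psi-\phi'$ vanishes at $a$ and $b$, equation (\ref{rec}) gives
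\[
e'=(\psi-\phi')_{a+b}=-(\psi-\phi')_c=e\,\Omega(b,c)/\Omega(b,a).
\]
The last ratio is positive. At the first step $\phi=0$, $e=1$ and $|\Omega|=\sinh(\pi|\kappa|/2)$. Numbering the steps by $j$, we conclude that
\begin{equation}
e_j=\frac{\sinh(\pi|\kappa|/2)}{|\Omega(b_j,c_j)|},\qquad\psi_{a_N}=\sum_{j\le N}e_j\,\frac{\Omega(b_j,a_N)}{\Omega(b_j,a_j)}. \label{sum}
\end{equation}

\smallskip\noindent
(iii) {\em The limiting density.} For commensurate $\eta$, put $x=\kappa\alpha/2$. At the last step $\delta_m=0$ and $\delta_b=-\delta_c$. So the square bracket in $v$ equals $e$, and $|\Omega(b,c)|=(m/bc)\,|\sinh x|\cosh x$. Therefore
\[
\hat\rho_*=\frac{m\sinh x}{4\sinh(\pi\kappa/2)}\,\frac{\cosh x}{\cosh\kappa y_1}.
\]
We let $y_1\uparrow\alpha/2$.

For incommensurate $\eta$ we let $N\to\infty$. Let $a'$ be any of $c_j,a_j,a_{j+1},\ldots$. Then, at fixed $\kappa$,
\begin{equation}
\Omega(b_j,a')=\frac\kappa2\Big(\frac{\delta_{b_j}}{b_j}-\frac{\delta_{a'}}{a'}\Big)\big(1+{\cal O}(\epsilon_{c_j}^2)\big) \label{est}
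\end{equation}
uniformly in $a'$. To see this, note that all errors involved are at most $\epsilon_{c_j}$ and that no cancellation occurs. Indeed, either $\delta_{a'}$ and $\delta_{b_j}$ have opposite signs, or $\epsilon_{a'}\le\epsilon_{b_j}$ and $a'\ge2b_j$.

By (\ref{est}), the $j$-th term of (\ref{sum}) equals its limit at $\kappa=0$ multiplied by
\[
\frac{\sinh(\pi\kappa/2)}{\pi\kappa/2}\,\big(1+{\cal O}(\epsilon_{c_j}^2)\big).
\]
The limits at $\kappa=0$ are positive and add up to $4\chi_{a_N}\to\infty$. Each single term is bounded in $N$, and $\epsilon_{c_j}\to0$. Hence $\hat\rho_*=\chi_{a_N}/\psi_{a_N}$ tends to $(\pi\kappa/8)/\sinh(\pi\kappa/2)$.

In both cases $\hat\rho_*$ converges pointwise to the transform of
\begin{equation}
\rho(\lambda)=\frac{\sin\alpha}{4\alpha}\,\frac1{\cosh2\lambda+\cos\alpha}, \label{rho}
\end{equation}
where $\sin\alpha/\alpha=1$ at $\alpha=0$. The convergence is dominated by an integrable function. In the commensurate case this is visible in the formula above. In the other case it holds because $\rho_*$ contains the convolution factor $G_{2,0}$. So $\rho_*\to\rho$ pointwise, and by Scheff\'e's lemma also in $L^1$.

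\smallskip\noindent
(iv) {\em The upper bound.} Take $X=PJ$. For the probe $\ell_2(\ii\lambda)$ put $f(\lambda)=\|\xi_X\|^2$ and $g(\lambda)={\rm Re}\,(\xi_M,\xi_X)$.

The difference of the two sides of (\ref{comp}) is a nonnegative quadratic form on $\cQ$ which vanishes at $M$. Its polarization between $M$ and $X$ must therefore vanish. This means that $g=\rho_**r$, where $r$ is the corresponding polarization of the form $r_X$. Since $r_M=1$, we have $r^2\le r_X$. The Cauchy--Schwarz inequality and (\ref{comp}) now give
\begin{equation}
|g(\lambda)-g(0)|^2\le\big(f(\lambda)+f(0)\big)\int\frac{(\rho_*(t+\lambda)-\rho_*(t))^2}{\rho_*(t+\lambda)+\rho_*(t)}\,\dd t. \label{CR}
\end{equation}
The integral is continuous with respect to $\rho_*\in L^1$, so we may replace $\rho_*$ by $\rho$.

Divide by $\lambda^2$ and let $\lambda\to0$, which is justified because $\rho'/\rho$ is bounded. By (\ref{fund}), $f(0)=\|PJ\|^2$ and $g'(0)=\|PJ\|^2/\sin\eta$. We obtain
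\[
\|PJ\|^2\le\sin^2\eta\int\frac{\rho'(\lambda)^2}{\rho(\lambda)}\,\dd\lambda .
\]
For $\alpha>0$ substitute $\tan(p/2)=\tan(\alpha/2)\tanh\lambda$. Then $p\in(-\alpha,\alpha)$, $\rho\,\dd\lambda=\dd p/8\alpha$ and $\rho'/\rho=-2\sin p/\sin\alpha$. So
\begin{equation}
\int\frac{\rho'^2}\rho\,\dd\lambda=\frac1{2\alpha}\int_{-\alpha}^\alpha\frac{\sin^2p}{\sin^2\alpha}\,\dd p=\frac{D_K}{2\sin^2\eta}. \label{fisher}
\end{equation}
For $\alpha=0$ the integral equals $1/3$, which is again $D_K/(2\sin^2\eta)$.

Thus $\|PJ\|^2\le D_K/2=\|\bar J\|^2$. By (\ref{Jbar}), $\bar J$ is the projection of $J$ onto a subspace of $\cK$, so $PJ=\bar J$. Lemma~\ref{l1} gives $D=D_K/4$.

\smallskip\noindent
(v) {\em The case $|\Delta|\ge1$.} On even rings, conjugation by $\sigma^{\rm z}$ on every second site sends $h^{(n)}(\Delta)$ to $-h^{(n)}(-\Delta)$ and $J^{(n)}$ to $-J^{(n)}$. So it suffices to treat $\Delta\ge1$.

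For $\Delta=\cosh\gamma>1$, replace $\sin$ by $\sinh$ and $\eta$ by $\gamma$ in $R_a$. For $\Delta=1$, replace $\sin x$ by $x$ and $\eta$ by $\gamma=1$, and read $\sinh x$ as $x$ below. The algebraic identities of section~\ref{s5} persist by analytic continuation and by a limit, respectively. So does (\ref{fund}), with $\sinh\gamma$ in place of $\sin\eta$.

For every $a\ge2$ put $\ell_a(w)=R_a(w)/\sinh(w+a\gamma/2)$. The products of off-diagonal entries are now positive, so after symmetrization $\ell_a(w)^\sharp=\ell_a(-\bar w)$. The eigenvalues of $\ell_a(w)^\uu$ are
\[
\sinh(w+(\tfrac a2-k)\gamma)/\sinh(w+\tfrac a2\gamma),\qquad0\le k<a .
\]
For $k>0$ they lie inside the unit disc when $|{\rm Re}\,w|<\gamma/2$. Hence the proofs of Lemmas~\ref{l5} and~\ref{l6} apply with $b=1$, $c=a-1$ and $\epsilon_b=\gamma$. The second summand of (\ref{split}) is now just the phase $\sinh(\ii\lambda-c\gamma/2)/\sinh(\ii\lambda+c\gamma/2)$. Inequality (\ref{poisson}) becomes
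\[
F_a(\cdot,0)\ge\frac{a^2-1}{2a^2}\,G*\big[F_{a+1}(\cdot,0)+F_{a-1}(\cdot,0)\big],\qquad G(\lambda)=\frac1{\gamma\cosh(\pi\lambda/\gamma)},
\]
with equality for $X=M$.

Take $V_X=F_N(\cdot,0)$. Then (\ref{comp}) and (\ref{CR}) hold as before. At least $N-2$ steps are needed to get from $2$ to $N$, so $4\rho_*$ is a convex combination of the convolution powers $G^{*j}$ with $j\ge N-2$. These are log-concave, hence unimodal, and so
\[
\|G^{*j}(\cdot+\lambda)-G^{*j}\|_{L^1}\le2|\lambda|\max G^{*j}\longrightarrow0\qquad(j\to\infty).
\]
The integral in (\ref{CR}) is at most $\|\rho_*(\cdot+\lambda)-\rho_*\|_{L^1}$, so it tends to zero as $N\to\infty$. Therefore $g$ is constant, and (\ref{fund}) gives $\|PJ\|^2=0$.
\end{proof}

\section{Applications: Drude weight and time-averaged current}
\label{s7}

\subsection{Dependence on the anisotropy}

By (\ref{fisher}) and the concavity of the sine, $D_K>\frac23\sin^2\eta$ whenever $\alpha>0$. The difference tends to zero as $m\to\infty$. Theorem~\ref{t2} thus shows that $D$ is discontinuous at every commensurate anisotropy in $(-1,1)$ and continuous at every other real $\Delta$, including $\Delta=\pm1$. This proves, at infinite temperature, the picture obtained from the Bethe ansatz \cite{idn,as}. In particular, spin transport has a ballistic component if and only if $|\Delta|<1$.

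\subsection{Order of limits}

For commensurate $\eta$, the exactly conserved operators on the ring give $\liminf_nD_n\ge D_K/4$ \cite{p14}. Lemma~\ref{l1} and Theorem~\ref{t2} give the matching upper bound, so $D_n\to D$. The same holds for $|\Delta|\ge1$, where $0\le\limsup_nD_n\le D=0$. In these cases the two limits in (\ref{D}) may be exchanged. For incommensurate $\eta$ we obtain only $\limsup_nD_n\le D$.

\subsection{Time-averaged spin current}

By the mean ergodic theorem and Theorem~\ref{t2},
\[
\lim_{t\to\infty}\frac1t\int_0^te^{\ii t'\cL}J\,\dd t'=\frac{\ii\sin^2\eta}2\int_\cD\frac{Y(\varphi)^\dagger-Y(\varphi)}{|\sin\varphi|^4}\,\dd\nu(\varphi)
\]
in the norm of $\cH$, for every $|\Delta|<1$. For commensurate $\eta$ this is the expression proposed in Ref.~\cite{p14} under the hypothesis of saturation, which is no longer needed. It also follows that any conserved pseudolocal operator orthogonal to all $Y(\varphi)$ and $Y(\varphi)^\dagger$ is orthogonal to the spin current.

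\section{Conclusions}

The conserved family of Refs.~\cite{pi13,p14,ppsa} exists throughout the easy-plane regime, and it determines the conserved part of the spin current. The infinite-temperature spin Drude weight is thereby known for every real anisotropy. The density (\ref{rho}) has the form of the density of states of the last Bethe strings in the hydrodynamic calculations \cite{uoks,cdv}. Here it appears as a harmonic measure, without reference to eigenstates.

Two natural extensions are not proved here. (i) We do not treat finite temperature. The tracial state is used both in Lemma~\ref{l2} and in the weights $d_i/d$ of Lemma~\ref{l4}. We expect these weights to be replaced by thermal occupation functions, but the necessary estimates for Gibbs states remain to be made. (ii) Completeness is established for the spin current only. A description of the whole space $\cK$ remains open.

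\end{document}
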